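# Optimal interior regularity of fractional $p$-harmonic functions for $p\ge 2/(1-s)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p\ge 2$, solutions of $(-\Delta_p)^su=0$ are known to be $C^{1,\alpha}$ when $p<2/(1-s)$. For larger $p$ it was not known whether they have a gradient, and Lipschitz continuity was expected to fail. We prove that for all $p\ge 2/(1-s)$ they are as regular as the function $t\mapsto|t|^{p-2}t$. They are smooth if $p$ is an even integer. Otherwise they belong to the Hölder class of order $p-1$, and this order is optimal. This completes the proof of the $C^{1,\alpha}$ conjecture for $p\ge2$.

## 1. Introduction

Let $d\ge1$, $0<s<1$, $p>1$ and $J(t)=|t|^{p-2}t$. A function $u$ is *$(s,p)$-harmonic* in an open set $\Omega\subset\mathbb R^d$ if $u\in W^{s,p}_{\rm loc}(\Omega)$, $\int|u|^{p-1}(1+|y|)^{-d-sp}dy<\infty$, and
$$\iint\frac{J(u(x)-u(y))\,(\varphi(x)-\varphi(y))}{|x-y|^{d+sp}}\,dx\,dy=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega).$$

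### Previous results

Di Castro, Kuusi and Palatucci [DKP] proved local boundedness and Hölder continuity. For $p\ge2$, Brasco, Lindgren and Schikorra [BLS] obtained every Hölder exponent below $\min\{1,sp/(p-1)\}$. Bögelein, Duzaar, Liao, Molica Bisci and Servadei [BDLMS] improved this to $\min\{1,sp/(p-2)\}$.

Using the Ishii–Lions method [IL], Biswas and Topp [BT] and then Biswas and Sen [BS] proved Lipschitz continuity, eventually for all $p<2/(1-s)$. Giovagnoli, Jesus and Silvestre [GJS] proved $C^{1,\alpha}$ regularity for $2\le p<2/(1-s)$. Zhang [Z] did so for bounded solutions when $1<p<2$ and $sp>p-1$. For the parabolic equation with $2<p<2/(1-s)$, Jesus, Sobral and Urbano [JSU] proved spatial Lipschitz estimates (see also [P1]), and gradient Hölder estimates followed in [P2].

In the remaining superquadratic range
$$p\ge\frac2{1-s},\qquad\text{equivalently}\qquad sp\le p-2,\tag{1.1}$$
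the best result we know of is $u\in C^{0,\gamma}_{\rm loc}$ for $\gamma<sp/(p-2)$. The authors of [BDLMS] point out that even the existence of a weak gradient is unknown there. According to [GJS, §1.2], solutions "are not expected to be Lipschitz for $p>2/(1-s)$".

### New results

Write $\beta>0$ as $n+\theta$, with $n\ge0$ an integer and $0<\theta\le1$, and put $\mathcal C^\beta=C^{n,\theta}$. Thus $\mathcal C^1$ is the Lipschitz class, and $J\in\mathcal C^{p-1}_{\rm loc}(\mathbb R)$.

**Theorem 1.** *Assume (1.1). Let $\beta=1$ or $\beta=p-1$; if $p$ is an even integer, $\beta$ may be any positive integer. Then every $(s,p)$-harmonic function in $\Omega$ belongs to $\mathcal C^\beta_{\rm loc}(\Omega)$. If $\Omega=B_2$, then for every $M\ge0$,*
$$\|u\|_{\mathcal C^\beta(B_1)}\le C\left[\|u\|_{L^\infty(B_2)}+\Big(\int_{|y|>2}\frac{|u(y)|^{p-1}}{|y|^{d+sp+M}}\,dy\Big)^{\frac1{p-1}}\right],\tag{1.2}$$
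*where $C=C(d,s,p,\beta,M)$.*

The choice $M=0$ gives the usual tail. For example, solutions are $C^{1,1}$ when $p=3$ and $s\le1/3$, and $C^\infty$ when $p=4$ and $s\le 1/2$.

**Theorem 2.** *Assume (1.1), and suppose $p$ is not an even integer. In every dimension there is a bounded $(s,p)$-harmonic function in $B_1$ that is not of class $\mathcal C^\beta$ near $0$ for any $\beta>p-1$.*

Combining Theorem 1 with [GJS, Theorem 1.1] gives the following.

**Corollary 3.** *For all $p\ge2$ and $0<s<1$, $(s,p)$-harmonic functions are locally $C^{1,\alpha}$ for some $\alpha=\alpha(d,s,p)>0$.*

We make no claim about $p<2$.

### Method

We follow the doubling-of-variables scheme of [JSU, §4], which goes back to [IL, BT, BS]. One compares the equation at two points $x,y$ maximizing a penalized difference. For short jumps one translates both points, and for long jumps one moves the difference onto the kernel.

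In [JSU] the gain comes from a cone of short jumps and has size about $|x-y|^{p-1-sp}$. The long jumps give an error of size about $|x-y|$, which forces $sp>p-2$. Our starting point is that the part of this error proportional to $u(x)-u(y)$ has a favourable sign. We use it as the main term.

To localize without losing this term, we double variables along a compactly supported deformation $x\mapsto x+\psi(x)h$. Such localized translations are familiar from the parameter trick [EPS]. Our treatment of the far field modulo polynomials is in the spirit of [DSV].

## 2. Preliminaries

From now on (1.1) holds, so $p>2$. We write
$$\nu=sp,\qquad k(z)=|z|^{-d-\nu},\qquad\delta_zu(x)=u(x)-u(x+z),$$
and $[\,\cdot\,]_{\gamma;E}$ for the Hölder seminorm on $E$. Fix $\beta$ as in Theorem 1, so that $J\in\mathcal C^\beta_{\rm loc}$. Increasing $M$ strengthens (1.2), so we assume that
$$M\text{ is an integer},\qquad M\ge(p-1)(\beta+1).$$
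In particular $M>\beta+1$ and $M>p$. Constants $c,C>0$ depend only on $d,s,p,\beta,M$ unless stated otherwise. We use the elementary inequality
$$c(|\xi|+|\zeta|)^{p-2}\le\frac{J(\xi)-J(\zeta)}{\xi-\zeta}\le C(|\xi|+|\zeta|)^{p-2}\qquad(\xi\neq\zeta).\tag{2.1}$$

We need only one qualitative fact from the existing theory.

> Under (1.1), $(s,p)$-harmonic functions are locally bounded [DKP, BLS] and belong to $C^{0,\gamma}_{\rm loc}$ for every $\gamma<\nu/(p-2)$ [BDLMS, Theorem 1.2].

If $u$ is $(s,p)$-harmonic in an interval $I$, then $u(x_1)$ is $(s,p)$-harmonic in $I\times\mathbb R^{d-1}$. This follows from Fubini's theorem and $\int_{\mathbb R^{d-1}}k(t,z')\,dz'=c|t|^{-1-\nu}$. So the quoted result, stated for $d\ge2$, also holds for $d=1$.

Fix $\gamma\in(\frac\nu{p-1},\frac\nu{p-2})$. Then
$$\gamma<1,\qquad\nu<\gamma(p-1)<\nu+1.\tag{2.2}$$

### Splitting the operator

Fix a smooth, positive, radial, radially nonincreasing function $k_1\le k$ with $k_1=k$ outside $B_1$. Put $k_r(z)=r^{-d-\nu}k_1(z/r)$ and $\kappa_r=k-k_r$. Then $0\le\kappa_r\le k\mathbf 1_{B_r}$ and
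$$k_r(z)\ge c(r+|z|)^{-d-\nu},\qquad|D^jk_r(z)|\le C_j(r+|z|)^{-d-\nu-j}.\tag{2.3}$$
Define the near and far parts
$$N_ru(x)=\int J(\delta_zu(x))\,\kappa_r(z)\,dz,\qquad F_r(x,t)=\int J(t-u(y))\,k_r(x-y)\,dy.$$
The function $F_r$ is $C^1$, is smooth in $x$, and satisfies
$$\partial_tF_r(x,t)=(p-1)\int|t-u(y)|^{p-2}k_r(x-y)\,dy\ge0.$$

Let $u$ be $(s,p)$-harmonic in $\Omega$. Since $\gamma(p-1)>\nu$, the integral $\int J(\delta_zu(x))k(z)\,dz$ converges absolutely and locally uniformly in $\Omega$, and is continuous there. The weak formulation therefore gives
$$N_ru(x)+F_r(x,u(x))=0\qquad\text{for every }x\in\Omega,\ r>0.\tag{2.4}$$

### Normalized solutions

Call $u$ *normalized* if it is $(s,p)$-harmonic in $B_8$ and
$$u(0)=0,\qquad|u|\le1\text{ in }B_8,\qquad\int_{|y|>8}|u|^{p-1}|y|^{-d-\nu-M}dy\le1.$$
For such $u$ put
$$m=1+\int|u|^{p-2}(1+|y|)^{-d-\nu}dy.$$
This number is finite but may be large. Constants never depend on it.

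**Lemma 4.** *Let $u$ be normalized and $0<r_0\le r\le1$. On $B_8\times[-1,1]$,*

*(a) $\partial_tF_r\ge cm-C$;*

*(b) $\|F_r\|_{\mathcal C^\beta}\le C(r_0)\big(m+[u]_{\gamma;B_5}^{\nu/\gamma}\big)$.*

*Proof.* For $|x|\le8$ we have $k_r(x-y)\ge c(1+|y|)^{-d-\nu}$. For $|t|\le1$ we have $|u|^{p-2}\le C(|t-u|^{p-2}+1)$. This gives (a).

In (b), constants may depend on $r_0$. For $\xi\in\mathbb R$,
$$\|J(\cdot-\xi)-J(-\xi)\|_{\mathcal C^\beta([-1,1])}\le C(1+|\xi|)^{p-2}.$$
By (2.3), the function $F_r(x,t)-F_r(x,0)$ thus has $\mathcal C^\beta$ norm at most $Cm$.

It remains to bound $f=F_r(\cdot,0)$. The normalization and (2.3) give $|D^Mf|\le C$ on $B_8$. Let $H_0=[u]_{\gamma;B_5}$. For $x\in B_1$, (2.4) gives
$$|f(x)|\le Cm+|N_ru(x)|\le Cm+\int\min\{2,H_0|z|^\gamma\}^{p-1}k(z)\,dz\le C(m+H_0^{\nu/\gamma}).$$
Hence the Taylor polynomial of $f$ at $0$ of degree $M-1$ is bounded on $B_1$ by $C(m+H_0^{\nu/\gamma})$, and so are its coefficients. Taylor's formula gives the same bound on $B_8$ for all derivatives of $f$ of order at most $M$. ∎

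## 3. Doubling of variables

The known Hölder estimates involve the tail with $M=0$. We need one for large $M$.

**Proposition 5.** *If $u$ is normalized, then $[u]_{\gamma;B_5}\le C$.*

*Proof.* Let $\varrho(x,y)=6-\max\{|x|,|y|\}$ and
$$H=\sup_{x\ne y\in\overline B_6}\varrho(x,y)^\gamma\,\frac{u(x)-u(y)}{|x-y|^\gamma}\ \ge\ [u]_{\gamma;B_5}.$$
We may assume $H\ge2$. Since $u$ is Hölder continuous on $\overline B_6$ with an exponent larger than $\gamma$, the supremum is attained at some pair $(x,y)$. Put
$$a=|x-y|,\qquad U=u(x)-u(y)\in(0,2],\qquad\varrho=\varrho(x,y).$$
Then $H=U(\varrho/a)^\gamma$, so $a/\varrho\le(2/H)^{1/\gamma}$.

Let $r=\Lambda a$, where $\Lambda\ge1$ is a constant chosen below. We may assume $H$ is so large that $r\le\varrho/12\le1/2$. Then also
$$U\ge Ha^\gamma/6,\qquad a/U\le6/H.\tag{3.1}$$
We claim that
$$|\delta_zu(x)|,\ |\delta_zu(y)|\le2U(|z|/a)^\gamma\qquad\text{for }|z|<2.\tag{3.2}$$
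For $|z|\le\varrho/2$ this follows from the definition of $H$. For $|z|>\varrho/2$ the right side is at least $H\ge2$.

Define
$$I=\int\big(U+|u(y)-u(\xi)|\big)^{p-2}k_r(x-\xi)\,d\xi.$$
By (2.3) and Lemma 4(a),
$$U^{p-2}r^{-\nu}\le CI,\qquad m\le C(1+I).\tag{3.3}$$
We subtract (2.4) at $y$ from (2.4) at $x$ and estimate four pieces.

*The main term.* By (2.1),
$$F_r(x,u(x))-F_r(x,u(y))\ge cUI.$$

*Short jumps.* For $|z|\le r$, comparison with the pair $(x+z,y+z)$ gives
$$u(x+z)-u(y+z)\le U(1-|z|/\varrho)^{-\gamma}\le U(1+2|z|/\varrho).$$
Thus $\delta_zu(x)-\delta_zu(y)\ge-2U|z|/\varrho$. Since $\gamma(p-2)+1>\nu$, we get from (2.1), (3.2) and (3.3) that
$$N_ru(x)-N_ru(y)\ge-CU^{p-1}\int_{B_r}\Big(\frac{|z|}a\Big)^{\gamma(p-2)}\frac{|z|}\varrho\,k(z)\,dz\ge-C\Lambda^{p-1}\frac a\varrho\,UI.$$

*Intermediate jumps.* The kernel $k_r-k_1$ vanishes outside $B_1$. Since $a\le r$, (2.3) gives
$$|(k_r-k_1)(x-\xi)-(k_r-k_1)(y-\xi)|\le\frac{Ca\,k_r(x-\xi)}{r+|y-\xi|}\,\mathbf 1_{\{|y-\xi|<2\}}.$$
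For $|y-\xi|<2$, (3.2) gives $a|u(y)-u(\xi)|/(r+|y-\xi|)\le2\Lambda^{\gamma-1}U$. Therefore
$$|(F_r-F_1)(x,u(y))-(F_r-F_1)(y,u(y))|\le C\Lambda^{\gamma-1}UI.$$

*Long jumps.* By Lemma 4(b) and (3.3),
$$|F_1(x,u(y))-F_1(y,u(y))|\le Ca(I+H^{\nu/\gamma}).$$

Adding the four pieces yields
$$UI\le C\Big(\Lambda^{\gamma-1}+\Lambda^{p-1}\frac a\varrho+\frac aU\Big)UI+CaH^{\nu/\gamma}.$$
Fix $\Lambda$ with $C\Lambda^{\gamma-1}\le1/4$. If $H$ exceeds a suitable constant, the whole first term on the right can be absorbed. Then (3.1), (3.3) and $\gamma(p-1)<\nu+1$ give
$$H^{p-1}\le CU^{p-1}a^{-\nu-1}\le CUI/a\le CH^{\nu/\gamma}.$$
Since $\nu/\gamma<p-1$, we conclude that $H\le C$. ∎

## 4. Doubling along a deformation

Let $\psi\in C_c^\infty(\mathbb R^d)$ with $0\le\psi\le1$. Let $0<|h|\le1$ with $|h|\,\|\nabla\psi\|_\infty\le1/2$. Then
$$\Phi(x)=x+\psi(x)h$$
is a diffeomorphism of $\mathbb R^d$ that preserves every ball containing the support of $\psi$. Write $v^h=v\circ\Phi$.

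Substituting $y=\Phi(x+z)$ in $\int J(v(\Phi(x))-v(y))\,\kappa_1(y-\Phi(x))\,dy$ gives
$$(N_1v)(\Phi(x))=N_1v^h(x)+|h|\int J(\delta_zv^h(x))\,e_h(x,z)\,dz,\tag{4.1}$$
where
$$|h|\,e_h(x,z)=\kappa_1\big(z-\delta_z\psi(x)\,h\big)\big(1+h\cdot\nabla\psi(x+z)\big)-\kappa_1(z).$$
We have $|\delta_z\psi(x)\,h|\le|z|/2$, $|D_x^j\delta_z\psi|\le C|z|$ and $|D^j\kappa_1(z)|\le C|z|^{-j}k(z)$. It follows that, uniformly in $h$,
$$|D_x^je_h(x,z)|\le C(j,\psi)\,k(z)\mathbf 1_{B_2}(z)\qquad(j\ge0).\tag{4.2}$$

For $\lambda>0$, call a normalized $u$ *$\lambda$-nondegenerate* if
$$\int|t-u(y)|^{p-2}(1+|y|)^{-d-\nu}dy\ge\lambda\qquad\text{for all }|t|\le1.$$
Then $\partial_tF_r\ge c\lambda$. Together with Lemma 4 and Proposition 5, this gives, for $0<r_0\le r\le1$,
$$\partial_tF_r\ge c_\lambda m,\qquad\|F_r\|_{\mathcal C^\beta}\le C(r_0)\,m\qquad\text{on }B_8\times[-1,1].\tag{4.3}$$
The constant $c_\lambda>0$ does not depend on $r_0$.

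**Proposition 6.** *If $u$ is normalized and $\lambda$-nondegenerate, then $[u]_{1;B_1}\le L$ for a constant $L=L(\lambda)\ge1$.*

*Proof.* Take $\psi=1$ on $B_1$, with support in $B_2$. The function $u^h-u$ is continuous and compactly supported in $B_2$. Suppose it has a positive maximum at $x$.

Then $\delta_zu^h(x)\ge\delta_zu(x)$ for all $z$, so $N_1u^h(x)\ge N_1u(x)$. By (2.4) at $x$ and $\Phi(x)$, (4.1), (4.2) and Proposition 5,
$$F_1(\Phi(x),u^h(x))-F_1(x,u(x))\le C|h|\int_{B_2}|z|^{\gamma(p-1)}k(z)\,dz\le C|h|.$$
By (4.3), the left side is at least $c_\lambda m\,(u^h-u)(x)-Cm|h|$. Since $m\ge1$, we obtain $u^h-u\le L|h|$ everywhere. In particular $u(x+h)-u(x)\le L|h|$ for all $x\in B_1$ and all small $h$. ∎

## 5. Removing the nondegeneracy assumption

**Lemma 7.** *Suppose that for every $\lambda>0$ there are $\rho_\lambda,C_\lambda>0$ such that $\|u\|_{\mathcal C^\beta(B_{\rho_\lambda})}\le C_\lambda$ for all normalized $\lambda$-nondegenerate $u$. Then Theorem 1 holds for the given $\beta$ and $M$.*

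*Proof.* Let $u$ be $(s,p)$-harmonic in $\Omega$ and not a.e. constant in $\mathbb R^d$. For $x\in\Omega$ and small $r$, a small multiple of $u(x+r\,\cdot)-u(x)$ is normalized. It is $\lambda$-nondegenerate for some $\lambda>0$, since the defining integral is positive and continuous in $t$. Hence $u\in\mathcal C^\beta_{\rm loc}(\Omega)$.

To prove (1.2), assume that the bracket is at most $1$, and write $\beta=n+\theta$ with $0<\theta\le 1$. For $x\in B_1$ let $\omega_x(r)=\sup_{B_r(x)}|u-u(x)|$, so that $\omega_x(1)\le2$. Let $r_x$ be the largest $r\in\{8^{-j}:j\ge1\}$ with $\omega_x(r)>2r^{\beta+1}$. Put $r_x=0$ if there is none. Then
$$\omega_x(r)\le Cr^{\beta+1}\qquad\text{for }r_x<r\le1.\tag{5.1}$$

Suppose $r_x>0$, and put
$$\tilde u(y)=\frac{u(x+r_xy)-u(x)}{C_*r_x^{\beta+1}}.$$
We use (5.1) for $|z|<1$ and the bound on the bracket for $|z|\ge1$. Since $\nu+M>(\beta+1)(p-1)$, this gives
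$$\int_{|z|>8r_x}|\delta_zu(x)|^{p-1}|z|^{-d-\nu-M}dz\le Cr_x^{(\beta+1)(p-1)-\nu-M}.$$
So $\tilde u$ is normalized for a suitable constant $C_*$.

Moreover $\tilde u(0)=0$ and $\sup_{B_1}|\tilde u|>2/C_*$. By Proposition 5, $B_2$ contains two balls of a fixed radius on which $|\tilde u|\le1/(2C_*)$ and $|\tilde u|\ge3/(2C_*)$, respectively. Thus $\tilde u$ is $\lambda$-nondegenerate with $\lambda$ independent of $u$ and $x$. Let $\rho=\rho_\lambda$. Scaling back gives
$$|D^ju(x)|\le Cr_x\quad(1\le j\le n),\qquad[D^nu]_{\theta;B_{\rho r_x}(x)}\le C.\tag{5.2}$$
If $r_x=0$, the first bound still holds, because (5.1) forces these derivatives to vanish.

If $\beta=1$, then (5.1) and (5.2) bound $|\nabla u|$ at every point of differentiability in $B_1$, and we are done. If $n\ge1$, take $x,y\in B_1$ with $r_x\ge r_y$. When $|x-y|<\rho r_x$, use the second bound in (5.2). Otherwise the first gives $|D^nu(x)-D^nu(y)|\le Cr_x\le C|x-y|$. ∎

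Proposition 6 and Lemma 7 prove **Theorem 1 for $\beta=1$**, for every $M$.

## 6. A scale at which the far field dominates

The next lemma is immediate when $sp<p-2$. Its purpose is to include the borderline case $sp=p-2$.

**Lemma 8.** *Let $\lambda>0$ and $\mu_0,R\ge1$, and let $L=L(\lambda)$. There are $\rho_0,\ell_0>0$ with the following property. For every normalized $\lambda$-nondegenerate $u$ there are $\rho\in[\rho_0,1/(RL)]$ and $\ell\in[\ell_0,L]$ such that $[u]_{1;B_{R\rho}}\le\ell$ and*
$$\partial_tF_\rho(x,t)\ge\mu_0\,\ell^{p-2}\rho^{p-2-\nu}\qquad\text{for }|x|\le R\rho,\ |t|\le R\rho\ell.$$

*Proof.* If $\nu<p-2$, take $\ell=L$ and $\rho$ small, and use $\partial_tF_\rho\ge c_\lambda$.

Let $\nu=p-2$. We will choose first a small $\varepsilon\in(0,1)$ and then a large integer $j_0$, both independently of $u$. Put $r_j=(\varepsilon^2/(8L))^j$ for $1\le j\le j_0$. Note that $|u(y)|\le L|y|$ on $B_8$.

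*Case 1: for some $r=r_j$ we have $|u|\le\varepsilon r$ on $B_{r/\varepsilon}$.* Splitting the integral at $|y|=r/\varepsilon$ and $|y|=8$ gives
$$r^{\nu+M}\int_{|y|>r}\frac{|u|^{p-1}}{|y|^{d+\nu+M}}\,dy\le Cr^{p-1}\big(\varepsilon^{p-1}+L^{p-1}\varepsilon^{M-1}+r^{M-1}\big)\le C(L\varepsilon r)^{p-1}.$$
Apply (1.2) with $\beta=1$ to $y\mapsto u(ry/2)$. It gives $[u]_{1;B_{r/2}}\le CL\varepsilon=:\ell$. Fix $\varepsilon$ so small that $\ell\le L$ and $\mu_0\ell^{p-2}\le c_\lambda$. Then $\rho=r/(2RL)$ works.

*Case 2: for every $j\le j_0$ there is $y_j\in B_{r_j/\varepsilon}$ with $|u(y_j)|>\varepsilon r_j$.* Let $E_j$ be the ball of radius $\varepsilon r_j/(2L)$ about $y_j$. On $E_j$ we have $|u|>\varepsilon r_j/2$, and therefore
$$E_j\subset\{\varepsilon r_j/(2L)<|y|<2r_j/\varepsilon\}\subset B_1.$$
These annuli are disjoint.

Take $\ell=L$ and $\rho=\varepsilon r_{j_0}/(4RL)$. For $x,t$ as in the statement and $y\in E_j$,
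$$|t-u(y)|\ge\varepsilon r_j/4,\qquad k_\rho(x-y)\ge c(r_j/\varepsilon)^{-d-\nu}.$$
Since $\nu=p-2$, each $E_j$ contributes at least $c(\varepsilon,L)>0$ to $\partial_tF_\rho(x,t)$. Choose $j_0$ with $j_0\,c(\varepsilon,L)\ge\mu_0L^{p-2}$. ∎

## 7. Higher regularity

**Proposition 9.** *Let $\beta>1$ be as in Theorem 1 and let $R=10\lceil\beta\rceil$. There is $\mu_0=\mu_0(d,p,\beta)\ge1$ with the following property. Let $v$ be $1$-Lipschitz on $B_R$, with $v(0)=0$ and*
$$N_1v(x)+G(x,v(x))=0\qquad\text{in }B_{R-1}.\tag{7.1}$$
*Suppose that $\partial_tG\ge\mu\ge\mu_0$ and $\|G\|_{\mathcal C^\beta}\le K\mu$ on $B_R\times[-R,R]$. Then $\|v\|_{\mathcal C^\beta(B_1)}\le C(K)$.*

*Proof.* Constants $C$ may depend on $K$, but not on $\mu$ or on the vector $h$ below. For an integer $0\le n<\beta-1$, put $\theta=\min\{1,\beta-1-n\}$ and fix
$$\frac\theta{1+\theta}<b<\theta.$$
Both $J$ and $G$ are locally $C^{n+1,\theta}$. For $10\le R'\le R$ we prove two implications:

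**(I)** a bound for $v$ in $C^{n,1}(B_{R'})$ gives a bound in $C^{n+1,b}(B_{R'-5})$;

**(II)** a bound for $v$ in $C^{n+1,b}(B_{R'})$ gives a bound in $C^{n+1,\theta}(B_{R'-5})$.

Applying them in turn for $n=0,\dots,\lceil\beta\rceil-2$ proves the proposition. We treat them together, with $\sigma=b$ in (I) and $\sigma=\theta$ in (II).

*Step 1: a linear equation.* Take $\psi=1$ on $B_{R'-5}$, with support in $B_{R'-4}$. For small $h\ne0$ and $0\le\tau\le1$, put
$$w=\frac{v^h-v}{|h|},\qquad V_\tau=(1-\tau)v+\tau v^h.$$
The functions $V_\tau$ are $2$-Lipschitz and are uniformly bounded in the same space as $v$. Extend $w$ by zero to $\mathbb R^d$.

For each fixed $h$ we have $w\in C^{n,1}$. Uniformly in $h$, the function $w$ is bounded in $C^n$ in case (I) and in $C^{n,b}$ in case (II). This follows from $|w|\le1$ and, when $v\in C^1$, from
$$w(x)=\psi(x)\frac h{|h|}\cdot\int_0^1\nabla v(x+\tau\psi(x)h)\,d\tau.$$

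Subtract (7.1) at $x$ from (7.1) at $\Phi(x)$ and use (4.1). For $x\in B_{R'-2}$ we get
$$\int A(x,z)\,\delta_zw(x)\,dz+q(x)w(x)=-\int J(\delta_zV_1(x))\,e_h(x,z)\,dz-f_0(x),\tag{7.2}$$
where
$$A(x,z)=\kappa_1(z)\int_0^1J'(\delta_zV_\tau(x))\,d\tau,\qquad q=\int_0^1\partial_tG\,d\tau,\qquad f_0=\psi\frac h{|h|}\cdot\int_0^1\nabla_xG\,d\tau.$$
The derivatives of $G$ are evaluated at $(x+\tau\psi(x)h,V_\tau(x))$. Thus $q\ge\mu$, and $q$ and $f_0$ have $C^{n,\theta}$ norm at most $C\mu$. Since $\nu\le p-2$, we also have $0\le A\le C|z|^{-d}\mathbf 1_{B_1}(z)$.

*Step 2: differentiation.* Let $|\alpha|=n$ and $W=\partial^\alpha w$. We may apply $\partial^\alpha$ to (7.2) under the integrals: for fixed $h$, all the resulting integrands are $O(|z|^{p-1}k(z))$. This gives
$$\int A(x,z)\,\delta_zW(x)\,dz+q(x)W(x)=f(x)\qquad\text{in }B_{R'-2}.\tag{7.3}$$
We claim that, for $x,y\in B_{R'-2}$ with $\eta=|x-y|\le1$,
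$$|f(x)-f(y)|\le C\mu\,\eta^\sigma.\tag{7.4}$$

The terms of $f$ that come from $qw$ and $f_0$ involve derivatives of $w$ of order at most $n-1$. They satisfy (7.4) by Step 1. The other terms are finitely many averages in $\tau$ of expressions
$$T(x)=\int_{B_2}J^{(j)}(\delta_zV_\tau(x))\prod_{i=1}^j\delta_zg_i(x)\;e(x,z)\,dz,\qquad0\le j\le n+1.$$
Here $|e|+|\nabla_xe|\le Ck(z)$. Each $g_i$ is a derivative of $V_\tau$ of order at most $n$, or a derivative of $w$ of order between $0$ and $n-1$.

Every $g\in\{V_\tau,g_1,\dots,g_j\}$ is therefore uniformly Lipschitz in case (I) and uniformly $C^{1,b}$ in case (II). Hence
$$\frac{|\delta_zg(x)|}{|z|}\le C,\qquad\frac{|\delta_zg(x)-\delta_zg(y)|}{|z|}\le CX(z),$$
where
$$X(z)=\begin{cases}\min\{1,\eta|z|^{-1}\}&\text{in (I)},\\ \min\{1,\eta|z|^{b-1}\}&\text{in (II)}.\end{cases}$$
By homogeneity, the integrand of $T$ equals
$$J^{(j)}\Big(\frac{\delta_zV_\tau}{|z|}\Big)\prod_{i=1}^j\frac{\delta_zg_i}{|z|}\cdot|z|^{p-1}e(x,z).$$
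The function $J^{(j)}$ is locally $\theta$-Hölder, and $|z|^{p-1}k(z)\le C|z|^{1-d}$ on $B_2$. So
$$|T(x)-T(y)|\le C\int_{B_2}(X^\theta+\eta)\,|z|^{1-d}dz\le C\eta^\sigma.$$
In the last step we used $X^\theta\le(\eta/|z|)^b$ in (I) and $X^\theta\le\eta^\theta|z|^{(b-1)\theta}$ in (II). This proves (7.4).

The same homogeneity argument gives
$$|A(x,z)-A(y,z)|\le C_0X(z)^\theta|z|^{-d}\mathbf 1_{B_1}(z).\tag{7.5}$$
In case (I) this uses only that $V_\tau$ is $2$-Lipschitz, so we may take $C_0=4[J']_{\theta;[-2,2]}$. In particular $C_0$ is then independent of $K$.

*Step 3: doubling.* Fix $\zeta\in\mathbb R^d$ with $0<\eta=|\zeta|\le1$. Suppose that the compactly supported function $W(\cdot+\zeta)-W$ has a positive maximum at $y$, and put $x=y+\zeta$. Then $x,y\in B_{R'-3}$, and $\delta_zW(x)\ge\delta_zW(y)$ for all $z$.

Subtract (7.3) at $y$ from (7.3) at $x$. Discarding the nonnegative term $\int A(x,z)(\delta_zW(x)-\delta_zW(y))\,dz$, we get
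$$\mu\,(W(x)-W(y))\le|f(x)-f(y)|+|q(x)-q(y)|\,|W(y)|+\int|A(x,z)-A(y,z)|\,|\delta_zW(y)|\,dz.$$
By (7.4) and (7.5), it follows that
$$\sup\big(W(\cdot+\zeta)-W\big)\le C\eta^\sigma+\frac{C_0}\mu\,[W]_{b;\mathbb R^d}\int_{B_1}X^\theta|z|^{b-d}dz.\tag{7.6}$$

In case (I), since $0<b<\theta$, the integral is at most $C_1\eta^b$ with $C_1=C_1(d,b,\theta)$. Increments with $|\zeta|>1$ are bounded by $2\|W\|_\infty\le C$. Therefore
$$[W]_b\le C+C_0C_1\mu^{-1}[W]_b.$$
The seminorm is finite, because $W$ is Lipschitz and compactly supported for fixed $h$. Choose $\mu_0\ge2C_0C_1$ for each of the finitely many $n$. Then $[W]_b\le C$.

In case (II), we already know that $[W]_b\le C$. The integral in (7.6) is at most $\eta^\theta\int_{B_1}|z|^{b-(1-b)\theta-d}dz\le C\eta^\theta$, since $b>\theta/(1+\theta)$. Hence $[W]_\theta\le C$.

On $B_{R'-5}$ we have $W=(\partial^\alpha v(\cdot+h)-\partial^\alpha v)/|h|$. These difference quotients are thus bounded in $C^{0,\sigma}$, uniformly in $h$. Letting $h\to0$ along the coordinate axes and using the Arzelà–Ascoli theorem proves (I) and (II). ∎

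**Proof of Theorem 1 for $\beta>1$.** Let $u$ be normalized and $\lambda$-nondegenerate. Take $R,\mu_0$ from Proposition 9, and then $\rho,\ell$ from Lemma 8. Put
$$v(x)=\frac{u(\rho x)}{\rho\ell},\qquad G(x,t)=\rho^\nu(\rho\ell)^{1-p}F_\rho(\rho x,\rho\ell t).$$
Then $v$ is $1$-Lipschitz on $B_R$, and (2.4) becomes (7.1).

We have $\partial_tG=\rho^{\nu+2-p}\ell^{2-p}\partial_tF_\rho$. By Lemma 8 and (4.3), on $B_R\times[-R,R]$,
$$\mu:=\inf\partial_tG\ge\max\{\mu_0,\ c_\lambda L^{2-p}m\},\qquad\|G\|_{\mathcal C^\beta}\le C(\lambda)\,m.$$
So Proposition 9 applies with $K=K(\lambda)$. It gives $\|u\|_{\mathcal C^\beta(B_{\rho_0})}\le C(\lambda)$, and Lemma 7 completes the proof. ∎

## 8. Sharpness: proof of Theorem 2

By the cylindrical extension in §2, it suffices to treat $d=1$. Consider the functions with
$$u(y)=\operatorname{sign}y\quad(1\le|y|\le2),\qquad u(y)=0\quad(|y|>2).$$
Among them, minimize
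$$\iint_{\min\{|x|,|y|\}<1}|u(x)-u(y)|^pk(x-y)\,dx\,dy.$$
The competitor equal to $x$ on $(-1,1)$ has finite energy. The direct method and strict convexity give a unique minimizer $u$, which is $(s,p)$-harmonic in $(-1,1)$. It is odd by uniqueness, and $|u|\le1$ by truncation.

*Step 1: $u>0$ on $(0,1)$.* For odd functions, the energy is twice the integral, over $x,y>0$ with $\min\{x,y\}<1$, of
$$|u(x)-u(y)|^pk(x-y)+|u(x)+u(y)|^pk(x+y).$$
Since $k(x-y)\ge k(x+y)$, replacing $u$ by $\operatorname{sign}(x)|u(x)|$ does not increase it. So $u\ge0$ on $(0,\infty)$.

If $u(x)=0$ for some $x\in(0,1)$, the equation gives $\int_0^\infty J(u(y))\,[k(x-y)-k(x+y)]\,dy=0$. This is impossible, since $u=1$ on $[1,2]$.

*Step 2: $\liminf_{x\uparrow1}u(x)>0$.* Suppose $u(x_0)<\varepsilon\le1/2$, where $x_0=1-2\tau$ and $0<\tau<1/8$. Let $\phi(y)=\varepsilon\min\{1,|y-x_0|/\tau\}$. Then $u+\phi$ attains its minimum over $(0,\infty)$ at a point $x$ with $|x-x_0|<\tau$ and $u(x)<\varepsilon$. Consequently
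$$u(x)-u(y)\le\varepsilon\min\{1,|x-y|/\tau\}\qquad(y>0).$$
Also $u(x)-u(y)\le-1/2$ on $[1,2]$, and the half-line $y<0$ contributes a bounded amount to the equation at $x$. Hence
$$0\le(C\varepsilon^{p-1}-c)\,\tau^{-\nu}+C.$$
This is false for a fixed small $\varepsilon$ and all small $\tau$.

Steps 1 and 2 show that $|u|$ is bounded away from zero on $\{r\le|y|\le2\}$, for each $r>0$.

*Step 3: $u'(0)>0$.* By Theorem 1, $u$ is $C^{1,\vartheta}$ near $0$ for some $\vartheta>0$. For small $r$ we may therefore differentiate (2.4) at $0$:
$$(N_ru)'(0)+\partial_xF_r(0,0)+\partial_tF_r(0,0)\,u'(0)=0.$$
The first term is bounded by $C\int_{-r}^r|z|^{p-2+\vartheta}k(z)\,dz\le Cr^\vartheta$. By Step 1 and the monotonicity of $k_r$,
$$\partial_xF_r(0,0)=\int J(u(y))\,k_r'(y)\,dy\le2\,(k(2)-k(1))<0.$$
Taking $r$ small gives $u'(0)>0$.

*Step 4: conclusion.* Suppose $u\in\mathcal C^\beta$ near $0$ for some $\beta>p-1$. Let $n=\lfloor p-1\rfloor\ge1$. Choose $0<\theta'<\theta<1$ with $p-1<n+\theta'$ and $n+\theta\le\beta$. Choose $r<1/4$ so that $u\in C^{n,\theta}$ and $u'>0$ on $[-2r,2r]$.

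Let $\chi\in C_c^\infty(-r,r)$ be even, with $\chi=1$ on $[-r/2,r/2]$. For $|x|<r/4$, the equation reads
$$\int J(\delta_zu(x))\,(\chi k)(z)\,dz+\int_{-2}^2J(u(x)-u(y))\,((1-\chi)k)(x-y)\,dy+J(u(x))\int_{|y|>2}k(x-y)\,dy=0.$$
The second integral involves only $r/4\le|y|\le2$, where $|u|$ is bounded away from zero. So it is a smooth function of $(x,u(x))$ near $x=0$.

The first integral equals $-\int J(z)\,Q_z(x)^{p-1}(\chi k)(z)\,dz$, where
$$Q_z(x)=\frac{u(x+z)-u(x)}z=\int_0^1u'(x+tz)\,dt.$$
These functions take values in a fixed compact subset of $(0,\infty)$. They satisfy $\|Q_z\|_{C^{n-1,\theta}}\le C$ and $\|Q_z\|_{C^{n,\theta}}\le C/|z|$. The standard composition and interpolation inequalities in Hölder spaces give
$$\|Q_z^{p-1}\|_{C^{n,\theta'}}\le C\big(1+\|Q_z\|_{C^{n,\theta'}}\big)\le C|z|^{\theta-\theta'-1}.$$
Since $|J(z)|k(z)=|z|^{p-2-\nu}\le1$ for $|z|<r$, the first integral is $C^{n,\theta'}$ in $x$.

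The factor multiplying $J(u(x))$ in the third term is smooth and positive. Hence $J\circ u\in C^{n,\theta'}$ near $0$. But $u$ is a local $C^{n,\theta}$ diffeomorphism fixing $0$, so $J\in C^{n,\theta'}$ near $0$. This is false, because $n+\theta'>p-1$ and $p$ is not an even integer. ∎

## 9. The parabolic equation behaves differently

Let $sp<p-2$ and $sp/(p-2)<\sigma<1$. Suppose $u$ and $v$ have norm at most $K$ in $C^{0,\sigma}(\mathbb R^d)$. Since $\min\{1,|z|\}^{\sigma(p-2)}k(z)$ is integrable, (2.1) gives
$$\|(-\Delta_p)^su-(-\Delta_p)^sv\|_\infty\le CK^{p-2}\|u-v\|_\infty.$$
Taking $v=0$ and $v=u(\cdot+h)$ shows that $\|(-\Delta_p)^su\|_{C^{0,\sigma}}\le CK^{p-1}$.

Picard iteration in a closed ball of $C^{0,\sigma}$, with the supremum metric, therefore solves $\partial_tu+(-\Delta_p)^su=0$ on some interval $(-T,T)$, with any prescribed bounded $C^{0,\sigma}$ function at $t=0$. So the Lipschitz theorem of [JSU] fails for $p>2/(1-s)$. The threshold $2/(1-s)$ is sharp for the evolution, although by Theorem 1 stationary solutions are regular beyond it.
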